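\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\rbar}{\bar{\rho}}
\newcommand{\kbar}{\bar{k}}
\newcommand{\Rloc}{R^{\mathrm{loc}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
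\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\rk}{rk}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\begin{document}
\title{Taylor--Wiles systems for non-big subgroups of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Taylor--Wiles method asks that the image of a residual representation be
`big', or at least `adequate': some cohomology groups should vanish, and some
vectors attached to the semisimple elements should span the Lie algebra.

We show that it is enough for these vectors to \emph{generate} the Lie algebra.
This holds over every global field and for every semisimple group in odd, very
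good characteristic, with no cohomological condition. The integral conclusions
of the method survive, including freeness over the deformation ring. Instead
of killing the dual Selmer group, we push the singular locus of the patched
ring into arbitrarily high codimension. For $\GL_n$ we find all the subgroups
which fail the new condition, for every $n$ and every odd $l$: they are
reducible, or induced from a normal subgroup of index $l$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
In the Taylor--Wiles method one allows ramification at auxiliary places, chosen
so that a dual Selmer group vanishes. The patched deformation ring is then a
power series ring over the local deformation rings, and lifting theorems,
$R=\mathbb{T}$ theorems and freeness theorems all follow from this. To find the
places one needs a hypothesis on the residual image. Clozel, Harris and Taylor
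\cite{cht} assumed it to be `big'. Barnet-Lamb \cite{bl}, building on Snowden
and Wiles \cite{sw}, showed that when $l$ is large compared to $n$ a subgroup of
$\GL_n(\bar\F_l)$ can fail to be big in essentially only three ways.

Thorne \cite{th12,th17} weakened `big' to `adequate'. Irreducible groups are
adequate when $l\geq 2(n+1)$ \cite{ghtt}, and with few exceptions when $l>n$
\cite{ght}. In general, however, both the spanning condition and the
cohomological condition can fail for an irreducible group \cite{gu,ght}. For
other reductive groups there are the `abundant' subgroups of \cite{bhkt} and the
more general `adequate' subgroups of Whitmore \cite{wh}. Here even taking $l$
large does not help: we shall see a maximal connected subgroup of $E_8$ whose
group of $\F_l$-points is inadequate for all large $l$.

Lifting theorems for some inadequate representations into $\GL_n$ are known;
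see for instance \cite{skw,th15,ant,kt,th26,dt}. They rely on other hypotheses
(such as $n=2$, ordinarity, a Steinberg place, or a congruence modulo a high
power of $l$), and their conclusions concern the support of a module of
automorphic forms rather than its structure. Our purpose is to recover the
whole of the method, integrally and for all groups, from a much weaker
hypothesis.

Let $l$ be an odd prime, $k/\F_l$ a finite extension, and $G$ a split reductive
group with Lie algebra $\fg$. A semisimple element $s\in G(k)$ determines a
torus, the connected center of its connected centralizer. Adequacy of
$\Gamma<G(k)$ includes the demand that the Lie algebras of these tori, for
$s\in\Gamma$, span $\fg$. We call $\Gamma$ \emph{ample} if they generate $\fg$
as a Lie algebra. Our main theorem is as follows. (Theorems \ref{thm:main} and
\ref{thm:patch} give the precise statement, which also allows $\GL_n$,
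similitude groups and disconnected groups.)

\begin{thm}\label{thm:intro}
Let $G$ be a split semisimple group for which the odd prime $l$ is very good,
$F$ a global field of characteristic different from $l$, and $\rbar:G_F\to G(k)$
a continuous representation, with $k$ large enough. Suppose that
$\rbar(G_{F(\zeta_l)})$ is ample. Fix local deformation conditions, and let
$\Rloc$ be the completed tensor product of their rings. Then for every $c\geq2$
there is a Taylor--Wiles system whose patched framed deformation ring
$R_\infty$ has the following properties.
\begin{enumerate}
\item $R_\infty$ is a flat relative complete intersection over $\Rloc$.
\item Its closed fiber is smooth outside a subset of codimension at least $c$.
\item For every prime $\fp$ of $\Rloc$, the ring $R_\infty/\fp R_\infty$ is a
domain.
\end{enumerate}
It follows that a module $M$ over the global deformation ring $R$ which admits
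the usual Taylor--Wiles or Calegari--Geraghty augmentations is supported on the
preimage of a union of components of $\Spec\Rloc$, and that $M$ is free over $R$
if $\Rloc$ is regular.
\end{thm}

Ampleness is much easier to understand than adequacy, even when $l$ is small.

\begin{thm}\label{thm:groups}
Let $l$ be odd.
\begin{enumerate}
\item A subgroup of $\GL_n(k)$ fails to be ample if and only if its
representation on $\kbar^n$ is reducible, or is induced from a normal subgroup
of index $l$.
\item Let $G$ be semisimple, with $l$ very good. If $\Gamma<G(k)$ is not ample,
then either $\Gamma$ has no regular semisimple element at all, or it lies in a
proper closed subgroup of $G_{\kbar}$ of maximal rank.
\item Let $G$ be simple, with $l$ very good and larger than twice every
coefficient of the highest root. If $\Gamma<G(k)$ is not ample, then either
every semisimple element of $\Gamma$ has semisimple connected centralizer, or
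$\Gamma$ lies in a proper closed subgroup of $G_{\kbar}$ of positive dimension.
\end{enumerate}
\end{thm}

For definite unitary groups the augmentations have been constructed, and we
get the following. (See \S\ref{ss:unitary} for the setting.)

\begin{cor}\label{cor:unitary}
Let $l$ be odd and $n$ arbitrary, and let $E$ be an imaginary CM field with
$\zeta_l\notin E$. Let $M$ be a space of $l$-adic automorphic forms on a
definite unitary group in $n$ variables attached to $E$, localized at a residual
representation $\bar r$, and let $\mathbb{T}$ be its Hecke algebra. Suppose that
the local deformation rings are formally smooth of the usual dimensions, and
that $\bar r(G_{E(\zeta_l)})$ is absolutely irreducible with no quotient of
order $l$. Then $R\cong\mathbb{T}$, this ring is a complete intersection, and
$M$ is free over it.
\end{cor}

\begin{rem}
Properties (1)--(3) in Theorem \ref{thm:intro} are unconditional. Its last
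sentence takes the automorphic input as a hypothesis, and for general $G$ and
$F$ the existence of that input is conjectural. We remove an obstacle on the
Galois side only. We also prove nothing for $l=2$, or for residual
representations which are not irreducible.
\end{rem}

We turn to the method. The patched ring is cut out of a power series ring over
$\Rloc$ by equations over which we have no direct control, and we study the
locus $Z$ in its closed fiber where their Jacobian drops rank. We begin with a
great many auxiliary places. A subvariety of small codimension must then be
ramified at most of them. So it contains a representation over a power series
ring $k'[[T]]$ whose image has tori of every available kind in its Zariski
closure. An algebraic group contains the brackets of its tangent vectors, so
ampleness forces this closure to contain $G$. That is enough to kill the dual
Selmer group over $k'((T))$ with further places, and doing so increases the
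codimension of $Z$. We repeat this as often as we like. For freeness, we observe
that the patched module has a presentation whose size is independent of the
system. Were it not free, it would fail to be locally free in bounded
codimension, and hence at a regular point, which is impossible.

Several ingredients are borrowed. The auxiliary local conditions are those of
Thorne \cite{th12} and Whitmore \cite{wh}, cut down to rank one. Choosing
auxiliary places with reference to a one-dimensional prime of characteristic
$l$ is an idea of Skinner and Wiles \cite{skw}, and Newton and Thorne \cite{nt}
show how conditions on the residual image can be traded for conditions on the
image of a lift. Patching with an ultrafilter is due to Scholze \cite{sch}, and
the depth argument to Diamond \cite{dia}, Fujiwara, and Calegari and Geraghty
\cite{cg}. The last step is in the spirit of Bruns's theorem \cite{bruns} that
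maximal Cohen--Macaulay modules of small rank are free over a hypersurface with
small singular locus. Singular patched rings were used to compute
multiplicities by Manning \cite{man}.

In section \ref{sec:ample} we define ampleness and fix our hypotheses. Section
\ref{sec:groups} proves Theorem \ref{thm:groups} and gives the example in $E_8$.
In section \ref{sec:tw} we set up Taylor--Wiles systems and show how to improve
one at a single point of its patched ring. Section \ref{sec:main} deduces the
main theorem and the corollary, and ends with some comments on the subgroups
which are left over.

\section{Ample image}\label{sec:ample}

\subsection{}
Throughout, $l$ is odd and $\cO$ is the ring of integers of a finite extension
of $\Q_l$, with residue field $k$. Let $\cG$ be a smooth affine group scheme over
$\cO$ such that $\cG^0$ is split reductive and $\cG/\cG^0$ is constant of order
prime to $l$. Let $G\subset\cG^0$ be a split reductive subgroup which is normal
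in $\cG$ and contains the derived group of $\cG^0$. We assume that one of the
following holds:
\begin{itemize}
\item[(SS)] $G$ is semisimple, and $l$ is very good for it (that is, $l$ divides
no coefficient of a highest root, nor $n$ for a factor of type $A_{n-1}$);
\item[(GL)] $G=\GL_n$.
\end{itemize}
The reader may keep $\cG=G$ in mind in the first case, and the group $\cG_n$ of
\cite{cht} in the second. Put $\fg=\Lie G_k$. In both cases $\fg\cong\fg^*$ as
$\cG^0$-modules. In case (SS) the center of $\fg$ is zero and $\fg$ is the sum of
the Lie algebras of the simple factors, each of which is a simple module. An
\emph{$l'$-element} is an element of finite order prime to $l$.

\begin{defn}
Let $\Gamma<\cG^0(k)$. A \emph{type} for $\Gamma$ is a pair $(s,\lambda)$, where
$s\in\Gamma$ is an $l'$-element and $\lambda:\Gm\to G_{\kbar}$ is a cocharacter,
such that:
\begin{itemize}
\item $\lambda$ commutes with $s$;
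\item the fixed spaces of $s$ and $\lambda(\Gm)$ in $\fg_{\kbar}$ satisfy
$\fg^s\subset\fg^\lambda$; and
\item the vector $X_\lambda=d\lambda(1)$ is nonzero.
\end{itemize}
Let $L(\Gamma)\subset\fg_{\kbar}$ be the Lie algebra generated by all these
$X_\lambda$. We say that $\Gamma$ is \emph{ample} if $L(\Gamma)=\fg_{\kbar}$.
\end{defn}

The first two conditions say that $\lambda$ is a central cocharacter of
$Z_G(s)^0$, so this agrees with the definition in the introduction. Clearly
$\Gamma$ normalizes $L(\Gamma)$. The definitions of big, abundant and adequate
subgroups each imply that the $X_\lambda$ span $\fg_{\kbar}$, so all such
subgroups are ample.

When $\Gamma<\GL_n(k)$, each projection $e$ onto an eigenspace of $s$ gives a
type, with $\lambda(t)=te+(1-e)$ and $X_\lambda=e$. These $e$ span $\kbar[s]$,
which contains $X_\lambda$ for every type $(s,\lambda)$. Thus \emph{$L(\Gamma)$
is the Lie algebra of matrices generated by the $l'$-elements of $\Gamma$}.

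\subsection{}\label{ss:hyp}
Let $F$ be a global field of characteristic different from $l$, let $\omega$ be
its mod $l$ cyclotomic character, and let $\rbar:G_F\to\cG(k)$ be continuous.
Let $F_0$ be the fixed field of $\rbar^{-1}(\cG^0(k))$, and put
$F_N=F_0(\zeta_{l^N})$ and $\Gamma=\rbar(G_{F_1})$. In case (GL), $G_F$ acts on
the center of $\fg$ by a character $\eta$ with values $\pm1$. The following is
in force in sections \ref{sec:tw} and \ref{sec:main}.

\begin{hyp}\label{hyp}
$\Gamma$ is ample. In case (GL) we also ask that $\Gamma$ have no quotient of
order $l$, and that $\eta\neq1$ and $\eta\neq\omega$.
\end{hyp}

We fix any types $(s_1,\lambda_1),\dots,(s_u,\lambda_u)$ such that the
$X_{\lambda_i}$ generate $\fg_{\kbar}$, and we take $k$ large enough that they
are defined over $k$.

\begin{lem}\label{lem:inv}
Assume Hypothesis \ref{hyp}, and let $N\geq1$.
\begin{enumerate}
\item $\rbar(G_{F_N})$ contains the $s_i$, and equals $\Gamma$ in case
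\textup{(GL)}.
\item $(\fg^*)^{G_{F_N}}$ is zero in case \textup{(SS)}, and is spanned by the
trace in case \textup{(GL)}.
\item $H^0(G_F,\fg)=H^0(G_F,\fg^*(1))=0$.
\end{enumerate}
\end{lem}
\begin{proof}
The group $\rbar(G_{F_N})$ is normal in $\Gamma$ of $l$-power index, whence (1).
A vector of $\fg$ fixed by $s_i$ commutes with $X_{\lambda_i}$, so a vector fixed
by all the $s_i$ is central. Since $\fg\cong\fg^*$, this gives (2), and (3)
follows using the conditions on $\eta$.
\end{proof}

\section{Group theory}\label{sec:groups}

\subsection{Linear groups}
In this section we extend scalars to $\kbar$. The main point is the following.

\begin{prop}\label{prop:lie}
Let $V$ be a $\kbar$-vector space of dimension $n$, and $\Gamma<\GL(V)$ a finite
irreducible group generated by its $l'$-elements. Then these elements generate
$\End V$ as a Lie algebra.
\end{prop}

Write $L$ for the Lie algebra they generate. It contains $1$ and acts
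irreducibly on $V$. The proof divides according to whether or not $L$ contains
three nonzero orthogonal idempotents with sum $1$.

\begin{lem}\label{lem:three}
If $L$ contains such idempotents $e_1,e_2,e_3$, then $L=\End V$.
\end{lem}
\begin{proof}
For $i\neq j$ put $L_{ij}=L\cap e_i(\End V)e_j$. As $l$ is odd, the joint
eigenspaces of the $\ad e_i$ on $L$ are the $L_{ij}$ and the block diagonal part
$L_0$. If $i,j,m$ are distinct then
\begin{equation}\label{eq:shorten}
L_{ij}L_{jm}=[L_{ij},L_{jm}]\subset L_{im}.
\end{equation}
Let $A$ be the associative algebra (not assumed unital) generated by the
$L_{ij}$. It is nonzero by irreducibility, and $[L,A]\subset A$ because $L_0$
normalizes each $L_{ij}$.

\begin{claim} $A=\End V$.
\end{claim}
Let $e$ be an eigenprojection of an $l'$-element of $\Gamma$. The eigenvalues
$0,1,-1$ of $\ad e$ are distinct, so $A$ is normalized by all $te+(1-e)$ with
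$t\in\kbar^\times$. These tori generate a connected group containing $\Gamma$.
That group normalizes the radical of $A$ and acts irreducibly on $V$, so the
radical is zero. It also fixes each central idempotent of $A$, so $A$ is simple
and contains $1$. Thus $V=V_1\otimes V_2$ and $A=\End V_1\otimes1$. Here
$\dim V_1>1$, since $A$ has nonzero nilpotent elements.

Derivations of $A$ are inner, so $e=x\otimes1+1\otimes y$, necessarily with $x$
and $y$ semisimple. If neither were scalar then $e$ would have at least three
eigenvalues, $l$ being odd. So $e$ lies in one of the two tensor factors.
Nonzero idempotents from different factors have nonzero product, and so every
$l'$-element of $\Gamma$ lies in one of the factors. If $\dim V_2>1$, then by
irreducibility each factor contains a non-scalar $l'$-element of $\Gamma$. Their
product is an $l'$-element lying in neither. This contradiction proves the claim.

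Let $J$ be the sum of the spaces $L_{i_0i_1}L_{i_1i_2}\cdots L_{i_{r-1}i_r}$, over
sequences $i_0,\dots,i_r$ in which all three indices occur. It is an ideal of
$A$. If $J=0$, then for each $i\neq j$ the algebra generated by $L_{ij}$ and
$L_{ji}$ is a proper ideal of $A$, hence zero, which is absurd. So $J=\End V$.

Take such a sequence with $i_0\neq i_r$. It has three consecutive distinct terms
$a,b,c$, and (\ref{eq:shorten}) lets us delete the middle term of any such
triple. If $r\geq3$ we can do this so that all three indices still occur.
Indeed, if $b$ occurs elsewhere we delete it. If not, we may suppose by symmetry
that some term precedes $a$, and it must be $c$. We then delete $a$, which does
occur elsewhere, as otherwise the whole sequence would be $c,a,b,c$. By
induction the space attached to our sequence lies in $L_{i_0i_r}$.

Hence $L$ contains $e_i(\End V)e_j$ for all $i\neq j$, and so contains every
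matrix of trace zero. By Burnside's theorem some element of $\Gamma$ has nonzero
trace. So does its semisimple part, and therefore $L=\End V$.
\end{proof}

\begin{lem}\label{lem:two}
If $L$ contains no such idempotents, then $n\leq2$.
\end{lem}
\begin{proof}
For $P<\Gamma$ let $\langle P\rangle$ denote its linear span. If $P$ has order
prime to $l$ then $\langle P\rangle$ is a semisimple algebra contained in $L$, so
\begin{equation}\label{eq:small}
\langle P\rangle\cong\kbar,\quad\kbar\times\kbar\quad\text{or}\quad M_2(\kbar).
\end{equation}
Let $Z$ be the group of scalars in $\Gamma$; we may assume $Z\neq\Gamma$. By
(\ref{eq:small}), every subgroup of $\Gamma/Z$ of order prime to $l$ embeds in
$\PGL_2(\kbar)$. Also an $l'$-element of $\Gamma$ has at most two eigenvalues.
Considering their ratio, we see that the only powers of an $l'$-element
$x\in\Gamma/Z$ which can be conjugate to $x$ are $x^{\pm1}$. Finally, $\Gamma$
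has no nontrivial normal $l$-subgroup, so its Fitting subgroup $P$ has order
prime to $l$.

We shall show that either $n\leq2$, or there is a normal subgroup $E$ of $\Gamma$
with $\langle E\rangle\cong M_2(\kbar)$ and $C_\Gamma(E)=Z$.

\smallskip
{\sl Case 1: $P\neq Z$.} Let $C=C_\Gamma(P)$. If $x\in C$ is an $l'$-element,
then (\ref{eq:small}) for the group generated by $P$ and $x$ shows that $x$ lies
in the center of $\langle P\rangle$. So $C$ is the direct product of a central
subgroup of order prime to $l$ and an $l$-group. The latter is normal in
$\Gamma$, hence trivial, and $C$ lies in the center of $\langle P\rangle$. If
$\langle P\rangle\cong\kbar\times\kbar$, then $C$ is abelian of index at most $2$,
and $n\leq2$. Otherwise we take $E=P$.

\smallskip
{\sl Case 2: $P=Z$.} Let $E$ be the product of the components of $\Gamma$. Then
$C_\Gamma(E)=Z$, and $EZ/Z$ is a nonempty product of nonabelian simple groups.
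Each of these has a noncyclic Sylow $2$-subgroup, by the theorems of
Feit--Thompson and Burnside, while a Sylow $2$-subgroup of $\Gamma/Z$ is cyclic
or dihedral. So $EZ/Z$ is simple with dihedral Sylow $2$-subgroups. By
Gorenstein and Walter \cite{gw}, such a group is $A_7$ or $\PSL_2(q)$ with
$q\geq5$ odd.

In $A_7$ both $5$-cycles and $7$-cycles are conjugate to their squares, so $A_7$
is excluded. Suppose $q$ is a power of a prime $p\neq l$. A Sylow $p$-subgroup
embeds in $\PGL_2(\kbar)$, so $q=p$. An element of order $p$ is conjugate to
$(p-1)/2$ of its powers, so $q=5$. Thus $q=5$ or $q$ is a power of $l$. As the
center of $E$ has order prime to $l$, $E$ is a quotient of $\SL_2(q)$. By
Clifford's theorem $V$ is a sum of nontrivial simple $E$-modules, and we must see
that they are all the same two-dimensional module.

Suppose $q=l^f$, and let $x\in\SL_2(q)$ have eigenvalues $\theta^{\pm1}$ of order
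$q+1$. The simple modules are the
$\bigotimes_{i<f}(\operatorname{Sym}^{d_i})^{(l^i)}$ with $d_i<l$. If
$\sum d_i\geq2$, then up to a common factor the eigenvalues of $x$ include
$1,\alpha,\beta,\alpha\beta$, where $\alpha=\theta^{2l^i}$ and
$\beta=\theta^{2l^j}$ for some $i,j$, possibly equal. Both $\alpha$ and $\beta$
have order $(q+1)/2\geq3$, so we get three distinct eigenvalues, which is not
allowed. So only Frobenius twists of the standard module occur. Only one of them
can occur, as the pairs $\theta^{\pm l^i}$ are distinct.

Suppose $q=5\neq l$. If $l>5$ we apply (\ref{eq:small}) to $E$. If $l=3$, an
element of order $5$ is conjugate to its inverse, so its eigenvalues on $V$ are
$\zeta^{\pm1}$ for a primitive fifth root of unity $\zeta$. The simple modules of
$\SL_2(5)$ in characteristic $3$ have dimensions $1,2,2,3,3,4,6$, and exactly one
of them, of dimension $2$, has no other eigenvalue.

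\smallskip
Given $E$, we have $V=V_1\otimes V_2$ with $\dim V_1=2$. The group $\Gamma/Z$
embeds in $\PGL(V_1)$, and $V_2$ is an irreducible projective representation of
$\Gamma/EZ$. Since $EZ/Z$ is an irreducible normal subgroup, Dickson's list of
the finite subgroups of $\PGL_2(\kbar)$ shows that $\Gamma/EZ$ is cyclic, except
when $\Gamma/Z\cong S_4$ and $\Gamma/EZ\cong S_3$. In the cyclic case, and in the
exceptional case when $l=3$, this forces $\dim V_2=1$. In the exceptional case
when $l\neq3$, we apply (\ref{eq:small}) to $\Gamma$ itself.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lie}]
By the two lemmas we may assume $n=2$. Then $L$ contains $1$ and an idempotent
$e$ of rank one. So $L$ is the sum of the diagonal matrices and some of the two
off-diagonal lines, and by irreducibility it contains both.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}(1)]
Let $\Gamma'$ be the subgroup generated by the $l'$-elements of $\Gamma$, so that
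$\Gamma/\Gamma'$ is an $l$-group. By Proposition \ref{prop:lie}, $\Gamma$ is
ample if and only if $\Gamma'$ is irreducible. If $V$ is reducible, or induced
from a normal subgroup of index $l$, then $\Gamma'$ is reducible. Conversely,
suppose $\Gamma$ is irreducible and $\Gamma'$ is not. Irreducible projective
representations of $l$-groups over $\kbar$ have dimension one, so $V|_{\Gamma'}$
is not isotypic. Hence $V$ is induced from a proper subgroup containing
$\Gamma'$, and that subgroup lies in a normal subgroup of index $l$.
\end{proof}

\begin{rem}
If $l\nmid n$ we may take $\cG=\GL_n$ and $G=\SL_n$. The vectors $ne-\rk e$ are
of the form $X_\lambda$ or zero, so every absolutely irreducible subgroup is
ample in this sense too. For deformations with fixed determinant and
$l\nmid 2n$, Hypothesis \ref{hyp} is thus just the absolute irreducibility of
$\rbar|_{G_{F(\zeta_l)}}$.
\end{rem}

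\subsection{Semisimple groups}

\begin{proof}[Proof of Theorem \ref{thm:groups}(2) and (3)]
Put $L=L(\Gamma)$, and let $H\supset\Gamma$ be its normalizer in $G$.

For (2), let $s\in\Gamma$ be regular semisimple and $T=Z_G(s)^0$. Then
$L\supset\Lie T$. The differentials of the roots are nonzero and distinct.
Indeed, the root lattice has index prime to $l$ in $X^*(T)$; and in each simple
factor, $l$ times a nonzero vector of the root lattice is more than twice as long
as a long root. So $L$ is the sum of $\Lie T$ and some root spaces, and
$H\supset T$. If $H=G$, then $L$ is an ideal containing $\Lie T$, and $L=\fg$.

For (3), suppose $Z_G(s)^0$ is not semisimple. Then it lies in a maximal proper
Levi subgroup. This is the centralizer of a cocharacter $\lambda$ which is a
prime-to-$l$ multiple of a fundamental coweight, and $(s,\lambda)$ is a type. By
the bound on $l$, the weights of $\lambda$ on $\fg$ are distinct modulo $l$. As
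$L$ is stable under $\ad X_\lambda$, we get $H\supset\lambda(\Gm)$. If $H=G$, then
$L$ is a nonzero submodule of $\fg$, and $L=\fg$.
\end{proof}

Here is the example promised in the introduction.

\begin{prop}
Let $H\cong\PGL_2$ be the subgroup of $G=E_8$ attached to the subregular
nilpotent orbit. For all large $l$ the group $H(\F_l)$ is ample, but the vectors
$X_\lambda$ do not span $\fg$.
\end{prop}
\begin{proof}
In characteristic zero $\Lie H$ is a maximal subalgebra, and $\fg$ is the sum of
the simple $H$-modules $V_a$ of highest weights
$a=2,10,14,18,22,26,28,34,38,46$ \cite{dyn}. For large $l$ these remain simple
and distinct for $H(\F_l)$, and the same partial sums are closed under the
bracket as in characteristic zero.

Let $S$ be a maximal torus of $H$. Its centralizer in $G$ is a Levi subgroup of
dimension $10$, whose Lie algebra has a center $\mathfrak{z}$ of dimension $7$.
For large $l$ there is $s\in H(\F_l)$ with $\fg^s=\fg^S$ (we take $S$ split). So
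$L(H(\F_l))$ contains $\mathfrak{z}$. It therefore contains $\Lie H$ properly,
and equals $\fg$.

On the other hand, any type is conjugate under $H(\kbar)$ to a pair with
$s\in S$, and then $X_\lambda\in\mathfrak{z}$. Let $w\in H$ invert $S$. Modulo
$Z_G(S)$ it represents the element $-1$ of the Weyl group of $E_8$, so it acts by
$-1$ on $\mathfrak{z}$. It acts by $(-1)^{a/2}$ on the zero weight space of $V_a$.
So no $X_\lambda$ has a component in $V_{28}$.
\end{proof}

\section{Taylor--Wiles systems}\label{sec:tw}

\subsection{}
We return to the setting of \S\ref{ss:hyp}. Fix a continuous lift
$\mu:G_F\to(\cG/G)(\cO)$ of the homomorphism induced by $\rbar$. Fix also a
finite nonempty set $S$ of places, containing those above $l$ and $\infty$,
outside which $\rbar$ and $\mu$ are unramified. A \emph{lifting} of $\rbar$, or
of its restriction to a decomposition group $G_v$, will be a continuous lift
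inducing $\mu$, with values in $\cG(A)$ for a complete local Noetherian
$\cO$-algebra $A$ with residue field $k$. A \emph{deformation} is a lifting up to
conjugation by $\widehat G(A)=\ker(G(A)\to G(k))$. For each $v\in S$ choose a
nonzero quotient $R_v$ of the universal local lifting ring, defining a
conjugation invariant condition, and put $\Rloc=\widehat\bigotimes_{v\in S}R_v$.

Let $(s,\lambda)$ be one of our fixed types, and let $\Phi\in\cG^0(A)$ lift $s$.
The scheme of cocharacters of $G$ is smooth, with tangent space
$\fg/\fg^\lambda$ at $\lambda$, and $s-1$ is invertible on this space. By Hensel's
lemma there is a unique lift $\lambda_\Phi:\Gm\to G_A$ of $\lambda$ which commutes
with $\Phi$. Its formation is compatible with change of $A$ (including extension
of the residue field) and with conjugation by $\widehat G(A)$.

\begin{defn}
A \emph{Taylor--Wiles place} of level $N\geq1$ and type $(s,\lambda)$ is a place
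$q\notin S$ which splits completely in $F_N$, with a choice of decomposition
group $G_q$ and Frobenius lift $\phi_q$ such that $\rbar(\phi_q)=s$.
\end{defn}

There are infinitely many of each level and type, by Lemma \ref{lem:inv}(1) and
the Chebotarev density theorem. Let $\Delta_q$ be the maximal $l$-power quotient
of $k(q)^\times$, viewed as a quotient of the inertia group $I_q$. At $q$ we allow
the liftings
$$\rho(\phi_q)=\Phi,\qquad\rho|_{I_q}=\lambda_\Phi\circ\chi,$$
where $\Phi$ lifts $s$ and maps to $\mu(\phi_q)$, and $\chi:\Delta_q\to1+\fm_A$ is
a character. Since $X_\lambda\neq0$, the lifting determines $(\Phi,\chi)$. So this
is a closed, conjugation invariant condition, represented by
$$R_q=\cO[[x_1,\dots,x_{\dim G},t_q]]/\big((1+t_q)^{\#\Delta_q}-1\big),$$
where $1+t_q$ is the value of $\chi$ on a chosen generator. The unramified
liftings are those with $t_q=0$.

For a finite set $Q$ of Taylor--Wiles places, let $R_Q$ represent the
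deformations unramified outside $S\cup Q$ which satisfy our local conditions. It
exists by Lemma \ref{lem:inv}(3), and is an algebra over $\cO[\Delta_Q]$, where
$\Delta_Q=\prod_{q\in Q}\Delta_q$. Let $R_Q^\square$ be the version with frames at
the places of $S$. It is an $\Rloc$-algebra, and a power series ring over $R_Q$ in
$\#S\dim G$ variables. We write $R=R_\emptyset$ and
$R^\square=R^\square_\emptyset$.

\begin{lem}\label{lem:pres}
Let $d=\#Q$. There is a presentation
$$R_Q^\square\cong\Rloc[[Y_1,\dots,Y_{d+h}]]\big/
\big(f_1,\dots,f_h,\ (1+t_q)^{\#\Delta_q}-1\ (q\in Q)\big),$$
in which the $t_q$ are among the variables, and $h$ is bounded in terms of $d$.
\end{lem}
\begin{proof}
This is the usual obstruction calculation (compare \cite[\S2.2]{cht}). Put
$\Sigma=S\cup Q$. Consider the unrestricted deformation ring of $G_{F,\Sigma}$,
framed at $\Sigma$, as an algebra over the completed tensor product of the
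unrestricted local lifting rings. Its relative tangent and obstruction spaces
are $H^1$ and $H^2$ of the shifted cone of
$$C^\bullet(G_{F,\Sigma},\fg)\to\bigoplus_{v\in\Sigma}C^\bullet(G_v,\fg).$$
By Poitou--Tate duality, the Euler characteristic formulae and Lemma
\ref{lem:inv}(3), both have dimension $r=\dim H^1(G_{F,\Sigma},\fg^*(1))$, and
$r\leq\dim H^1(G_{F,S},\fg^*(1))+d\dim G$. So this algebra has a presentation with
$r$ variables and $r$ relations. Now base change to the $R_v$ and $R_q$, and set
the $d\dim G$ framing variables at $Q$ equal to zero. This gives the lemma, with
$h=r+d\dim G$.
\end{proof}

\subsection{Passing to the limit}

\begin{defn}
A \emph{Taylor--Wiles system} of size $d$ is a sequence $\bQ=(Q_N)_{N\geq1}$, where
$Q_N$ consists of distinct Taylor--Wiles places $q_{1,N},\dots,q_{d,N}$ of level
$N$, and the type of $q_{j,N}$ depends only on the index $j$. An
\emph{enlargement} of $\bQ$ is a system obtained by adding further indices.
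\end{defn}

Fix a nonprincipal ultrafilter on the positive integers. We say `for almost all
$N$' to mean for all $N$ in some member of it, and write $\prod^*$ for the
ultraproduct over $N$. Put
$$R_\bQ=\varprojlim_j\ {\textstyle\prod^*}R_{Q_N}/\fm^j,$$
and define $R_\bQ^\square$ in the same way. For fixed $j$ the rings
$R_{Q_N}/\fm^j$ have bounded cardinality, so $R_\bQ/\fm^j\cong R_{Q_N}/\fm^j$ for
almost all $N$. The ring $R_\bQ^\square$ is a power series ring over $R_\bQ$ in
$\#S\dim G$ variables. The $t_{q_{j,N}}$ define elements $t_1,\dots,t_d$ of $R_\bQ$,
and setting some of them equal to zero gives the ring of the system with those
indices removed.

In Lemma \ref{lem:pres}, $h$ is constant for almost all $N$, the $f_i$ converge
along the ultrafilter by compactness, and the other relations tend to zero. So
\begin{equation}\label{eq:pres}
R_\bQ^\square\cong\Rloc[[Y_1,\dots,Y_{d+h}]]/(f_1,\dots,f_h).
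\end{equation}
Let $B_\bQ=R_\bQ^\square\otimes_{\Rloc}k$ be the closed fiber, and $\Omega_\bQ$ its
module of continuous differentials over $k$. This module is the cokernel of the
Jacobian matrix of the $f_i$. We put
$$Z_\bQ=\{\fp\in\Spec B_\bQ:\dim\Omega_\bQ\otimes\kappa(\fp)>d\},$$
the closed subset on which that matrix has rank less than $h$.

\subsection{Arcs}
An \emph{arc} is a local $k$-algebra homomorphism $y:B_\bQ\to A=k'[[T]]$, with
$k'/k$ finite. Every prime of $B_\bQ$ with one-dimensional quotient is the kernel
of an arc, as one sees by normalizing. With $K=k'((T))$, define the \emph{defect}
of $y$ by
$$\delta_\bQ(y)=\dim_K(\Omega_\bQ\otimes_yK)-d\geq0.$$
It is positive exactly when $\ker y\in Z_\bQ$. An arc for $\bQ$ is also an arc for
any enlargement, with the new $t_j$ sent to zero.

Choose liftings representing the universal deformations over the $R_{Q_N}$, and
put $A_m=A/T^m$. For each $m$ and almost all $N$, the arc gives a representation
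$\rho_{m,N}:G_F\to\cG(A_m)$. Together these define a homomorphism of abstract
groups
$$\rho_y:\Pi={\textstyle\prod^*}G_F\longrightarrow\cG(A)$$
lifting $\rbar$. We shall be especially interested in the subgroup
$\Pi_\infty=\prod^*G_{F_N}$.

Put $\fg_m=\fg\otimes A_m$ and $W_m=\fg^*(1)\otimes A_m$, with $G_F$ acting through
$\rho_{m,N}$, and put $W=\varprojlim W_m$, which is a $\Pi$-module. For $q\in Q_N$,
the module $\Der_\cO(R_q,A_m)$ is a module of cocycles $G_q\to\fg_m$ containing the
coboundaries. It is free of rank $\dim G+1$, because the relation defining $R_q$
has zero derivative in characteristic $l$. Let $L_{q,m}$ be its image in
$H^1(G_q,\fg_m)$. Define the dual Selmer group
$$D_{m,N}=\{\psi\in H^1(G_{F,S\cup Q_N},W_m):\psi|_{G_q}\in L_{q,m}^\perp
\text{ for all }q\in Q_N\},$$
and put $D_m=\prod^*D_{m,N}$.

\begin{lem}\label{lem:defect}
The $D_m$ form an inverse system under reduction, and $\cD_\bQ(y)=\varprojlim D_m$
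is a free $A$-module of rank $\delta_\bQ(y)$. If $\bQ'$ is an enlargement of $\bQ$,
then $\cD_{\bQ'}(y)$ is a saturated submodule of $\cD_\bQ(y)$. In particular
$\delta_{\bQ'}(y)\leq\delta_\bQ(y)$.
\end{lem}
\begin{proof}
Let $\mathrm{Sel}$ be the group of classes in $H^1(G_{F,S\cup Q_N},\fg_m)$ which are
trivial at $S$ and lie in $L_{q,m}$ at each $q\in Q_N$. A derivation
$R_{Q_N}^\square\to A_m$ over $\Rloc$ amounts to such a class together with a
trivialization at each $v\in S$. Since $H^0(G_F,\fg_m)=0$, the module of these
derivations has length
$$\len\mathrm{Sel}+\sum_{v\in S}\len H^0(G_v,\fg_m).$$
We have $\len L_{q,m}-\len H^0(G_q,\fg_m)=m$ and $H^0(G_F,W_m)=0$. So the
Greenberg--Wiles formula \cite[8.7.9]{nsw} shows that the displayed length is
$md+\len D_{m,N}$. For almost all $N$ the module of derivations is
$\operatorname{Hom}(\Omega_\bQ,A_m)$. Thus $D_m$ is finite, and
\begin{equation}\label{eq:length}
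\len D_m=m\,\delta_\bQ(y)+O(1).
\end{equation}

As $H^0(G_F,W_1)=0$, the map $T:W_m\to W_{m+1}$ identifies
$H^1(G_{F,S\cup Q_N},W_m)$ with the $T^m$-torsion of $H^1(G_{F,S\cup Q_N},W_{m+1})$.
This map is dual to the reduction $\fg_{m+1}\to\fg_m$, which carries $L_{q,m+1}$
onto $L_{q,m}$. Hence it identifies $D_m$ with $D_{m+1}[T^m]$. So $D=\varinjlim D_m$
has $D[T^m]=D_m$, and by (\ref{eq:length}) it is the sum of
$(K/A)^{\delta_\bQ(y)}$ and a finite module. Under these identifications reduction
becomes multiplication by $T$, so $\cD_\bQ(y)$ is the Tate module of $D$.

At a place $q$ added in an enlargement, $\rho_{m,N}$ is unramified and $L_{q,m}$
contains the unramified classes. So $L_{q,m}^\perp$ consists of unramified classes,
and the new module $D'$ is contained in $D$. The quotient of their Tate modules
embeds in the Tate module of $D/D'$, which is torsion free.
\end{proof}

Call an arc \emph{well ramified} if for each $i=1,\dots,u$ there is an index $j$
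of type $(s_i,\lambda_i)$ with $y(t_j)\neq0$. This property is unaffected by
enlargement. The next lemma is where the Lie bracket enters.

\begin{lem}\label{lem:dense}
If $y$ is well ramified, then the Zariski closure of $\rho_y(\Pi_\infty)$ in
$\cG^0(\bar K)$ has identity component $G$.
\end{lem}
\begin{proof}
Since $A$ is a $k$-algebra, the image of $\rho_y(\Pi_\infty)$ in $\cG/G$ is finite.
So we need only show that the closure contains $G$. Given $i$, choose $j$ as in
the definition. The Frobenius lifts at the places $q_{j,N}$, and elements of
inertia mapping to the chosen generators, define $\phi,\sigma\in\Pi_\infty$ with
$$\rho_y(\sigma)=\nu_i(1+y(t_j)),\qquad\text{where }
\nu_i=(\lambda_i)_{\rho_y(\phi)}.$$
The unit $1+y(t_j)$ has infinite order, so the closure contains $\nu_i(\Gm)$. The
vectors $X_{\nu_i}\in\fg\otimes A$ reduce to the $X_{\lambda_i}$, so by Nakayama's
lemma they generate the Lie algebra $\fg\otimes A$. The smooth closed subgroup of
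$G_{\bar K}$ generated by the $\nu_i(\Gm)$ therefore has Lie algebra
$\fg\otimes\bar K$, and is the whole group.
\end{proof}

\subsection{Lowering the defect}

\begin{prop}\label{prop:lower}
If $y$ is a well ramified arc for $\bQ$, then there is an enlargement $\bQ'$ with
$\delta_{\bQ'}(y)=0$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:defect} and induction, it is enough to find, for a given
nonzero element of $\cD_\bQ(y)$, an enlargement such that $\cD_{\bQ'}(y)$ does not
contain it. Its image in $D_m$ is represented by finitely many elements of
$\prod^*Z^1(G_F,W_m)$. So we may choose representatives $(\psi_{m,N})_N$ which are
compatible as $m$ varies. They define a cocycle $\psi:\Pi\to W$. Write
$\overline W=W\otimes_A\bar K$.

\smallskip
{\sl Step 1: $\psi:\Pi_\infty\to\overline W$ is not a coboundary.} We first note that
restriction $H^1(G_F,W_m)\to H^1(G_{F_N},W_m)$ is injective. Its kernel is
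$H^1(\Gal(F_N/F),W_m^{G_{F_N}})$. By Lemma \ref{lem:inv}(2), the coefficient module
is zero in case (SS), and is $A_m(\eta\omega)$ in case (GL). The group
$\Gal(F_N/F)$ has a central Sylow $l$-subgroup, and $\eta\omega\neq1$, so the kernel
vanishes in both cases.

If $\psi|_{\Pi_\infty}$ were a coboundary over $\bar K$, it would be one over $K$.
Then $T^a\psi|_{\Pi_\infty}$ would be the coboundary of an element of $W$ for some
$a$. For each $m$ and almost all $N$, the class of $T^a\psi_{m,N}$ would vanish on
$G_{F_N}$, and hence on $G_F$. But $\cD_\bQ(y)$ is torsion free.

\smallskip
{\sl Step 2: there exist $i$ and $\gamma\in\Pi_\infty$ such that}
\begin{equation}\label{eq:detect}
\rbar(\gamma)=s_i\quad\text{and}\quad
\langle\psi(\gamma),X_\nu\rangle\neq0,\quad\text{where }
\nu=(\lambda_i)_{\rho_y(\gamma)}.
\end{equation}
Suppose not. Let $H$ be the Zariski closure of the image of
$$(\psi,\rho_y):\Pi_\infty\to\overline W\rtimes\cG^0(\bar K),$$
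and let $U$ be the identity component of $H\cap\overline W$ (all groups being taken
reduced). By Lemma \ref{lem:dense}, $H^0$ maps onto $G$, and so $U$ is stable
under $G$.

We first show that $U=0$. Fix $i$. Let $Y$ be the set of pairs $(w,\Phi)$ such that
$\langle w,X_\nu\rangle=0$ for some $G$-conjugate $\nu$ of $\lambda_i$ commuting with
$\Phi$. This set is constructible. It contains the image of
$\{\gamma\in\Pi_\infty:\rbar(\gamma)=s_i\}$, since a lift of $\lambda_i$ to $A$ is
conjugate to $\lambda_i$. That set of $\gamma$ is a coset of a subgroup of finite
index, so $Y$ contains a dense open subset of some component of $H$. The
component maps onto a coset of $G$ in $\cG^0$, and every such coset contains
regular semisimple elements. We can therefore choose $(w,\Phi)$ in our open subset
with $\Phi$ regular semisimple.

For $x$ in a dense open subset of $U$ we have $(x+w,\Phi)\in Y$. Only finitely many
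conjugates $\nu$ of $\lambda_i$ commute with $\Phi$, and $U$ is irreducible. So for
one of them $\langle x+w,X_\nu\rangle=0$ for all $x\in U$, whence
$\langle U,X_\nu\rangle=0$. The annihilator of $U$ in $\fg\otimes\bar K$ is a
$G$-stable subspace, hence an ideal, and we have shown that it contains every
$X_{\lambda_i}$. So $U=0$.

Thus $H^0\to G$ is an isogeny, possibly inseparable, and $H^0$ is reductive. We
claim that the rational cohomology group $H^1(H^0,\overline W)$ vanishes. In case
(GL) it is $\Ext^1_{H^0}(V,V)$ for the simple module $V=\bar K^n$, and a simple
module for a connected reductive group has no self-extensions
\cite[II.2.12]{jan}. In case (SS), pass to simply connected covers. There are no
exceptional isogenies in good characteristic, so on each simple factor our
isogeny is a power of Frobenius, up to isomorphism. Hence $\overline W$ is a sum
of modules, each of which is a Frobenius twist of the adjoint module of one
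factor. For odd $l$, Frobenius twisting does not change $H^1$ of a simple module
\cite[II.10.17]{jan}. The adjoint module is simple, so it is the induced module
of the highest root, and induced modules have no higher cohomology
\cite[II.4.13]{jan}. The claim follows by the K\"unneth formula.

The first projection $H\to\overline W$ is an algebraic cocycle extending $\psi$. By
the claim, after subtracting a coboundary it vanishes on $H^0$, and then it takes
values in $\overline W^G$. Subtracting a coboundary does not alter the pairing in
(\ref{eq:detect}), because $\rho_y(\gamma)$ fixes $X_\nu$. In case (SS) we have
$\overline W^G=0$, contrary to Step 1. In case (GL) the new cocycle is
$\gamma\mapsto a(\gamma)\tr$ for a homomorphism $a:\Pi_\infty\to\bar K$. Some
$X_{\lambda_i}$ has nonzero trace, and so $a$ vanishes on the coset where
$\rbar(\gamma)=s_i$. Hence $a$ factors through $\rbar(\Pi_\infty)=\Gamma$. This group
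has no quotient of order $l$, so $a=0$, again contrary to Step 1.

\smallskip
{\sl Step 3: the new places.} Take $\gamma=(\gamma_N)$ as in (\ref{eq:detect}), and
fix $m$ such that the pairing there is nonzero modulo $T^m$. For almost all $N$,
the Chebotarev density theorem gives a place $q\notin S\cup Q_N$, split completely
in $F_N$, with
$$\rho_{m,N}(\phi_q)=\rho_{m,N}(\gamma_N),\qquad
\psi_{m,N}(\phi_q)=\psi_{m,N}(\gamma_N).$$
It is a Taylor--Wiles place of level $N$ and type $(s_i,\lambda_i)$, and we add it to
$Q_N$. For the other $N$ we add any new place of this level and type. Call the
result $\bQ'$.

The derivation $\partial/\partial t_q$ gives the element $\chi\cup X_\nu$ of $L_{q,m}$.
Here $\chi:G_q\to\Z/l$ is a ramified character, and $X_\nu$ is viewed in
$H^0(G_q,\fg_m)$. Its local pairing with $\psi_{m,N}$ is the cup product of $\chi$
with $\langle\psi_{m,N},X_\nu\rangle$, which is a nonzero unramified homomorphism
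$G_q\to A_m(1)$. By local class field theory this cup product is nonzero. So the
class of $\psi$ does not lie in $\cD_{\bQ'}(y)$.
\end{proof}

\section{The main result}\label{sec:main}

\subsection{}
We can now prove the first part of Theorem \ref{thm:intro}, in the generality of
section \ref{sec:ample}.

\begin{thm}\label{thm:main}
Assume Hypothesis \ref{hyp}, and let $c\geq2$. There is a Taylor--Wiles system
$\bQ$, of size $d$ say, such that:
\begin{enumerate}
\item in \textup{(\ref{eq:pres})} the $f_i$ form a regular sequence modulo the
maximal ideal of $\Rloc$, so that $R_\bQ^\square$ is flat over $\Rloc$ and
$\dim B_\bQ=d$;
\item $\dim Z_\bQ\leq d-c$; and
\item for every prime $\fp$ of $\Rloc$, the ring $R_\bQ^\square/\fp R_\bQ^\square$ is
a domain of dimension $\dim\Rloc/\fp+d$.
\end{enumerate}
\end{thm}
\begin{proof}
Choose $m>c+\dim B_\emptyset$, and begin with a system having $m$ indices of each
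type $(s_i,\lambda_i)$. To obtain (2), it suffices to apply the following claim
finitely often.

\begin{claim}
Let $\bQ$ be a system of size $d$ with at least $m$ indices of each type. If
$\dim Z_\bQ>d-c$, then there is an enlargement $\bQ'$, of size $d'$, with
$\dim Z_{\bQ'}-d'<\dim Z_\bQ-d$.
\end{claim}

Let $Y$ be a component of $Z_\bQ$ of maximal dimension. Suppose the $t_j$ of some
one type all vanished on $Y$. The at most $d-m$ others cut $Y$ down to a subset
of $\Spec B_\emptyset$, so we would have
$$\dim Y\leq\dim B_\emptyset+d-m<d-c.$$
So we can choose one $t_j$ of each type such that their product does not vanish
on $Y$. We have $\dim Y>0$, and the punctured spectrum of a Noetherian local ring
is Jacobson. So $Y$ has a one-dimensional point at which the product is nonzero.
In other words, $Y$ contains the kernel of a well ramified arc.

Choose one such arc for each $Y$. Applying Proposition \ref{prop:lower} to each in
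turn, we get an enlargement $\bQ'$ for which they all have defect zero. No defect
increases, by Lemma \ref{lem:defect}. Hence the closed set
$Z_{\bQ'}\cap\Spec B_\bQ$ is contained in $Z_\bQ$, as may be checked on points of
dimension at most one. It contains none of the $Y$, so its dimension is less than
$\dim Z_\bQ$. But it is cut out of $Z_{\bQ'}$ by the $d'-d$ new $t_j$. The claim
follows from Krull's theorem.

Now take $\bQ$ satisfying (2). Every component of $\Spec B_\bQ$ has dimension at
least $d$, so is not contained in $Z_\bQ$. Off $Z_\bQ$, the Jacobian criterion
\cite[Theorem 30.4]{mat} shows that the $f_i$ are part of a regular system of
parameters. So every component has dimension exactly $d$, and the $f_i$ form a
regular sequence in $k[[Y_1,\dots,Y_{d+h}]]$. Flatness follows from
\cite[Corollary to Theorem 22.5]{mat}. This is (1).

For (3), let $C$ be the normalization of $\Rloc/\fp$. It is a complete local
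domain, finite over $\Rloc/\fp$. By flatness $R_\bQ^\square/\fp R_\bQ^\square$ embeds
in the local ring
$$C'=C[[Y_1,\dots,Y_{d+h}]]/(f_1,\dots,f_h),$$
which is finite over it. This ring is flat over $C$ of dimension $\dim C+d$, and
it is equidimensional by Krull's theorem. It suffices to show that $C'$ is normal.

Since $C$ is excellent, the fibers of $C\to C[[Y_1,\dots,Y_{d+h}]]$ are regular. So
those of $C\to C'$ are complete intersections, and $C'$ inherits Serre's condition
$(S_2)$ from $C$. The locus in $\Spec C'$ where the Jacobian has rank less than $h$
has dimension at most $\dim C+d-c$, by (2), and hence codimension at least $c$.
A prime of $C'$ of height at most one thus lies outside this locus. It also lies
over a prime of $C$ of height at most one, where $C$ is regular. So $C'$ is regular
there by the Jacobian criterion, and Serre's criterion applies.
\end{proof}

\begin{rem}
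The ring $B_\bQ$ does not depend on the $R_v$, so a single system serves for all
choices of local conditions. Note too that $\fp$ in (3) may have residue
characteristic $l$. Thus the components of $R_\bQ^\square$ match those of $\Rloc$
both before and after reduction modulo the maximal ideal of $\cO$, as they do for
a power series ring.
\end{rem}

\subsection{Patching}
We formulate the automorphic input as in \cite{cg,kt2}. Let $l_0\geq0$ be an
integer, and suppose that $\Rloc$ is equidimensional of dimension
$$1+\#S\dim G-l_0.$$
(Recall that $S$ includes the infinite places. When $l_0=0$ this is the usual
numerical coincidence.) Let $M$ be an $R$-module. By \emph{augmentations} of $M$ we
mean the following data, for every finite set $Q$ of Taylor--Wiles places of our
fixed types, including $Q=\emptyset$:
\begin{itemize}
\item a complex $C_Q$ of finite free $\cO[\Delta_Q]$-modules, in homological
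degrees $0,\dots,l_0$;
\item an $\cO[\Delta_Q]$-algebra homomorphism $R_Q\to\End_{D(\cO[\Delta_Q])}(C_Q)$,
such that $H_0(C_\emptyset)=M$ as $R$-modules; and
\item a quasi-isomorphism $C_Q\otimes_{\cO[\Delta_Q]}\cO\simeq C_\emptyset$ which is
$R_Q$-linear on $H_0$.
\end{itemize}
For $l_0=0$ these are just $R_Q$-modules which are finite free over $\cO[\Delta_Q]$
and have coinvariants $M$.

\begin{thm}\label{thm:patch}
Assume Hypothesis \ref{hyp}, and suppose that $M\neq0$ admits augmentations.
\begin{enumerate}
\item The support of $M\otimes_RR^\square$ in $\Spec R^\square$ is the preimage of a
union of irreducible components of $\Spec\Rloc$.
\item If $\Rloc$ is regular, then $M$ is free over $R$. If moreover $l_0=0$, then $R$
is a complete intersection, finite and flat over $\cO$.
\end{enumerate}
\end{thm}
\begin{proof}
We may take the $C_Q$ to be minimal, so that their ranks are independent of $Q$.
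Let $b_0$ be the rank in degree $1$. Let $a$ and $b_1$ be the numbers of generators
and relations in a minimal presentation of $M$ over $R$, and put $b=b_0+b_1$.
Choose $c>\max(ab,1)$, and take $\bQ$ as in Theorem \ref{thm:main}. Note that $a$
and $b$ were fixed before $\bQ$.

Put $\Lambda=\cO[[t_1,\dots,t_d]]$ and $\fa=(t_1,\dots,t_d)$. For an open ideal $J$,
the ring $\Lambda/J$ is a quotient of $\cO[\Delta_{Q_N}]$ for large $N$. So we may
form
$$C_\infty=\varprojlim_J\ {\textstyle\prod^*}\,C_{Q_N}\otimes\Lambda/J,$$
a complex of finite free $\Lambda$-modules with the same ranks as the $C_Q$. For
fixed $J$ the homology of $C_{Q_N}\otimes\Lambda/J$ has bounded cardinality, so is
killed by a fixed power of the maximal ideal of $R_{Q_N}$. Thus $R_\bQ$ acts on
$H_*(C_\infty)=\varprojlim H_*(C_\infty/J)$, extending the action of $\Lambda$. The
module $M_\infty=H_0(C_\infty)$ satisfies $M_\infty/\fa M_\infty\cong M$ as a module
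over $R_\bQ/\fa R_\bQ=R$.

By Theorem \ref{thm:main}, $\dim R_\bQ=\dim\Lambda-l_0$, and this bounds the
dimension of $H_*(C_\infty)$. Over a regular local ring, a complex of finite free
modules in degrees $0,\dots,l_0$ whose homology is nonzero of codimension at least
$l_0$ is a resolution of its $H_0$, and that module has depth $l_0$ less than the
ring \cite[Lemma 6.2]{cg}. So $M_\infty$ is a maximal Cohen--Macaulay
$R_\bQ$-module. The support of $M_\infty\otimes_{R_\bQ}R_\bQ^\square$ is therefore a
union of components, and by Theorem \ref{thm:main}(3) each of these is the
preimage of a component of $\Spec\Rloc$. Reducing modulo $\fa$ gives (1).

Now let $\Rloc$ be regular. By Theorem \ref{thm:main} and the Jacobian criterion,
$R_\bQ^\square$ is a complete intersection domain which is regular at all primes
of height less than $c$. The same is then true of $R_\bQ$. Choose an exact sequence
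$$0\to P\to R_\bQ^a\to M_\infty\to0.$$
It is minimal, so the ideal $I$ generated by the coordinates of the elements of
$P$ is proper. Tensoring over $\Lambda$ with $\cO$ gives an exact sequence
$$\Tor_1^\Lambda(M_\infty,\cO)\to P/\fa P\to R^a\to M\to0.$$
The first term is a subquotient of $\cO^{b_0}$. By Nakayama's lemma $P$ is
generated by $b$ elements, and so $I$ is generated by $ab$ elements.

Let $\mathfrak{q}$ be a prime minimal over $I$. Its height is at most $ab<c$, so
$(R_\bQ)_{\mathfrak{q}}$ is regular, and the maximal Cohen--Macaulay module
$(M_\infty)_{\mathfrak{q}}$ is free. Its rank is $a$, because
$I\subset\mathfrak{q}$. Hence $P_{\mathfrak{q}}=0$. As $R_\bQ$ is a domain, $P=0$.
Thus $M_\infty\cong R_\bQ^a$, and $M\cong R^a$.

If $l_0=0$ then $M$, and hence $R$, is finite free over $\cO$. So $R$ is the
one-dimensional quotient of the $(d+1)$-dimensional complete intersection $R_\bQ$
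by $d$ elements, and is a complete intersection.
\end{proof}

This completes the proof of Theorem \ref{thm:intro}.

\subsection{Unitary groups}\label{ss:unitary}
We explain the setting of Corollary \ref{cor:unitary}, which is that of
\cite[\S6]{th12}. Let $F$ be totally real and $E/F$ a totally imaginary quadratic
extension, unramified at all finite places. Take a unitary group in $n$ variables
for $E/F$ which is compact at infinity and quasi-split at all finite places.
Suppose that the finite places of $S$ split in $E$. Fix a weight, and a level which
is hyperspecial outside $S$ and small enough that the arithmetic stabilizers have
no element of order $l$. Let $M$ be the resulting space of $\cO$-valued automorphic
forms, localized at a non-Eisenstein maximal ideal, and $\mathbb{T}$ the localized
algebra of unramified Hecke operators acting on it.

There is a representation $r:G_F\to\cG_n(\mathbb{T})$, where
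$\cG_n=(\GL_n\times\GL_1)\rtimes\Z/2$, and we write $\bar r$ for its reduction. We
assume that $k$ contains the eigenvalues of the elements of $\bar r(G_E)$. The
local hypothesis in the corollary is that for each finite $v\in S$, the lifting
$r|_{G_v}$ satisfies a condition whose ring $R_v$ is a power series ring over $\cO$.
The number of variables is to be $n^2$ if $v\nmid l$, and
$n^2+[F_v:\Q_l]\,n(n-1)/2$ if $v\mid l$. At infinite places we impose no condition.
We obtain a surjection $R\to\mathbb{T}$.

\begin{proof}[Proof of Corollary \ref{cor:unitary}]
Take $\cG=\cG_n$ and $G=\GL_n$. Then $F_0=E$, and $\eta$ is the quadratic character
of $E/F$, which differs from $\omega$ since $\zeta_l\notin E$. So Hypothesis
\ref{hyp} holds, by Theorem \ref{thm:groups}(1). We may take all our types to be
given by projections onto single eigenspaces.

The representation $\bar r$ is odd, by Bella\"iche and Chenevier \cite{bc}. So at
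an infinite place $R_v$ is a power series ring in $n^2-n(n-1)/2$ variables. Thus
$\Rloc$ is regular of dimension $1+n^2\#S$, and $l_0=0$.

For our types, the local condition at $q$ is the one introduced in
\cite[\S4]{th12}: the lifting is the sum of an unramified part and a part lifting
the chosen eigenspace, on which inertia acts by scalars. For a set $Q$ of such
places, Thorne constructs a direct summand of a space of forms of deeper level
at $Q$, and shows that it is an $R_Q$-module, finite free over $\cO[\Delta_Q]$, with
coinvariants $M$. (See Propositions 5.9 and 5.12 and the proof of Theorem 6.8 in
\cite{th12}. Adequacy is used there only to choose $Q$.) So $M$ admits
augmentations, and Theorem \ref{thm:patch}(2) applies. Since $R$ then acts
faithfully on $M$, the map $R\to\mathbb{T}$ is an isomorphism.
\end{proof}

In particular, since $\mathbb{T}$ is Gorenstein, the Hecke eigenspace in $M\otimes k$
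has dimension $\rk_\cO M/\rk_\cO\mathbb{T}$. That is, the multiplicity modulo $l$ is the
same as in characteristic zero.

\subsection{}
We end by asking what happens to the subgroups which are not ample. Of the three
kinds of non-big subgroup of $\GL_n$ in \cite{bl}, those with an Artin tensor factor
cause no trouble of their own, and induced ones cause trouble only when the
induction is from a normal subgroup of index $l$.

Reducible subgroups are a real obstacle to our argument, and so more generally
are subgroups of a proper connected subgroup $H\subset G$ of maximal rank. If
$s\in H$, then every type $(s,\lambda)$ has $\lambda$ valued in $H$. So every
Taylor--Wiles place permits ramification inside $H$, and the dimension count in
Theorem \ref{thm:main} does not let us avoid the $H$-valued deformations.

Outside type $A$ there are also small irreducible subgroups with no types at all.
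An example is $(\Z/2)^3\subset G_2$, whose nontrivial elements have centralizer
$\mathrm{SO}_4$. These would seem to need auxiliary places of a different kind.

\begin{thebibliography}{BHKT19}

\bibitem[ANT20]{ant} P.~Allen, J.~Newton and J.~Thorne, \emph{Automorphy lifting
for residually reducible $l$-adic Galois representations, II}, Compos. Math.
\textbf{156} (2020).

\bibitem[BL10]{bl} T.~Barnet-Lamb, \emph{Non-big subgroups for $l$ large}, arXiv
preprint, 2010.

\bibitem[BC11]{bc} J.~Bella\"iche and G.~Chenevier, \emph{The sign of Galois
representations attached to automorphic forms for unitary groups}, Compos. Math.
\textbf{147} (2011).

\bibitem[BHKT19]{bhkt} G.~B\"ockle, M.~Harris, C.~Khare and J.~Thorne,
\emph{$\hat G$-local systems on smooth projective curves are potentially
automorphic}, Acta Math. \textbf{223} (2019).

\bibitem[Bru81]{bruns} W.~Bruns, \emph{The Eisenbud--Evans generalized principal
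ideal theorem and determinantal ideals}, Proc. Amer. Math. Soc. \textbf{83} (1981).

\bibitem[CG18]{cg} F.~Calegari and D.~Geraghty, \emph{Modularity lifting beyond
the Taylor--Wiles method}, Invent. Math. \textbf{211} (2018).

\bibitem[CHT08]{cht} L.~Clozel, M.~Harris and R.~Taylor, \emph{Automorphy for some
$l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES
\textbf{108} (2008).

\bibitem[Dia97]{dia} F.~Diamond, \emph{The Taylor--Wiles construction and
multiplicity one}, Invent. Math. \textbf{128} (1997).

\bibitem[DT26]{dt} A.~Dotto and J.~Thorne, \emph{On the modularity of residually
reducible Galois representations of rank 2}, arXiv:2610.41764.

\bibitem[Dyn57]{dyn} E.~Dynkin, \emph{Semisimple subalgebras of semisimple Lie
algebras}, Amer. Math. Soc. Transl. (2) \textbf{6} (1957).

\bibitem[GW65]{gw} D.~Gorenstein and J.~Walter, \emph{The characterization of
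finite groups with dihedral Sylow 2-subgroups}, J. Algebra \textbf{2} (1965).

\bibitem[Gur12]{gu} R.~Guralnick, \emph{Adequate subgroups II}, Bull. Math. Sci.
\textbf{2} (2012).

\bibitem[GHTT12]{ghtt} R.~Guralnick, F.~Herzig, R.~Taylor and J.~Thorne,
\emph{Adequate subgroups}, appendix to \cite{th12}.

\bibitem[GHT15]{ght} R.~Guralnick, F.~Herzig and P.~H.~Tiep, \emph{Adequate groups
of low degree}, Algebra Number Theory \textbf{9} (2015).

\bibitem[Jan03]{jan} J.~C.~Jantzen, \emph{Representations of algebraic groups},
2nd ed., Amer. Math. Soc., 2003.

\bibitem[KT17a]{kt} C.~Khare and J.~Thorne, \emph{Automorphy of some residually
$S_5$ Galois representations}, Math. Z. \textbf{286} (2017).

\bibitem[KT17b]{kt2} C.~Khare and J.~Thorne, \emph{Potential automorphy and the
Leopoldt conjecture}, Amer. J. Math. \textbf{139} (2017).

\bibitem[Man21]{man} J.~Manning, \emph{Patching and multiplicity $2^k$ for Shimura
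curves}, Algebra Number Theory \textbf{15} (2021).

\bibitem[Mat86]{mat} H.~Matsumura, \emph{Commutative ring theory}, Cambridge
University Press, 1986.

\bibitem[NSW08]{nsw} J.~Neukirch, A.~Schmidt and K.~Wingberg, \emph{Cohomology of
number fields}, 2nd ed., Springer, 2008.

\bibitem[NT23]{nt} J.~Newton and J.~Thorne, \emph{Adjoint Selmer groups of
automorphic Galois representations of unitary type}, J. Eur. Math. Soc.
\textbf{25} (2023).

\bibitem[Sch18]{sch} P.~Scholze, \emph{On the $p$-adic cohomology of the
Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018).

\bibitem[SkW99]{skw} C.~Skinner and A.~Wiles, \emph{Residually reducible
representations and modular forms}, Publ. Math. IH\'ES \textbf{89} (1999).

\bibitem[SnW09]{sw} A.~Snowden and A.~Wiles, \emph{Bigness in compatible systems},
arXiv preprint, 2009.

\bibitem[Tho12]{th12} J.~Thorne, \emph{On the automorphy of $l$-adic Galois
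representations with small residual image}, J. Inst. Math. Jussieu \textbf{11}
(2012).

\bibitem[Tho15]{th15} J.~Thorne, \emph{Automorphy lifting for residually reducible
$l$-adic Galois representations}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem[Tho17]{th17} J.~Thorne, \emph{A 2-adic automorphy lifting theorem for
unitary groups over CM fields}, Math. Z. \textbf{285} (2017).

\bibitem[Tho26]{th26} J.~Thorne, \emph{Towards the Fontaine--Mazur conjecture for
$\GL_2$}, arXiv:2608.07186.

\bibitem[Whi22]{wh} D.~Whitmore, \emph{The Taylor--Wiles method for reductive
groups}, arXiv:2205.05062.

\end{thebibliography}

\end{document}
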